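# The canonical class of a foliation on subvarieties of numerical dimension zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Suppose that the canonical class of a foliation has degree zero on a projective curve. We prove that it is torsion there, unless an algebraic curve tangent to the foliation passes through every point of the curve at which the foliation is regular. We also obtain a version for subvarieties of any dimension, and a lower bound for heights.*

## §0. Introduction

We follow [19] for the numerical dimension $\kappa_\sigma$. Let $X$ be a normal complex projective variety, and let $\mathcal F$ be a foliation of rank $r\ge1$ on $X$ with $K_{\mathcal F}$ $\mathbb Q$-Cartier. Let $X^\circ$ be the open set where $X$ is smooth and $\mathcal F$ is regular. We call $p\in X^\circ$ *transcendental* if no algebraic curve has a branch at $p$ contained in the local leaf through $p$.

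**Theorem 1.** *Let $Y$ be a connected projective manifold, and let $\varphi:Y\to X$ be a morphism whose image contains a transcendental point. Then $\varphi^*K_{\mathcal F}$ is pseudo-effective, and*
$$\kappa_\sigma(Y,\varphi^*K_{\mathcal F})=0\quad\Longrightarrow\quad\kappa(Y,\varphi^*K_{\mathcal F})=0 .$$
*In particular, if $\varphi^*K_{\mathcal F}$ is numerically trivial, then it is torsion.*

Section 1 deals with the case where $Y$ is a curve, and Section 2 reduces the general case to it. Section 3 contains the applications.

The question behind this statement is the borderline case of the theorem of F. Bogomolov and M. McQuillan [3] and J.-B. Bost [5]. They show that if $T_{\mathcal F}$ is ample on a projective curve $C\subset X^\circ$, then the leaves meeting $C$ are algebraic. F. Campana and M. Păun [6] extend this to movable classes. These criteria need strictly positive degrees. In degree zero one would like $K_{\mathcal F}|_C$ to be torsion, as it is when $K_{\mathcal F}$ is semi-ample. However, abundance fails for foliations, already on surfaces [18].

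Torsion has been established under global hypotheses, namely for mildly singular foliations with $K_{\mathcal F}\equiv0$ on all of $X$. See [16], [9] for codimension one, [10] for rank one, and [7] for algebraically integrable foliations. In Theorem 1 the subvariety $\varphi(Y)$ need not be invariant, and need not move. Nothing is assumed about the positivity of $K_{\mathcal F}$ away from it, or about the singularities of $\mathcal F$.

Some hypothesis on the leaves is necessary. If $L$ is a non-torsion line bundle of degree zero on a curve, the canonical bundle of the ruling of $\mathbb P(\mathcal O\oplus L)$ restricts to $L$ on a section. In rank one, rational leaves are the only obstruction for curves in $X^\circ$ (Corollary 1). In higher rank we produce algebraic curves in the leaves, but we do not prove that they can be chosen rational.

The main ingredient of the proof is an interpolation estimate along a leaf, which we deduce from the multiplicity bound of A. Gabrielov and A. Khovanskii [12]. It yields non-zero Wronskians of controlled arithmetic size, and we compare this size with the Néron–Tate height. Jets along leaves are also the basic tool of [3], [5] and [6]. A. Etesse [11] used Wronskians to obtain pseudo-effectivity for foliations by curves. The idea that transcendence methods force flat line bundles to be torsion appears in C. Simpson's work [20].

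## §1. Proof of Theorem 1 in the case of curves

Steps 1.A–1.C take place on $X$, and will be used again in Sections 2 and 3. The *size* of a non-zero polynomial $P$ with integer coefficients is
$$s(P):=1+\deg P+\log\|P\|_1 ,$$
where $\|P\|_1$ is the sum of the absolute values of its coefficients.

### 1.A *Coordinates along the leaves*

Every point of $X^\circ$ has a neighbourhood $U\subset X^\circ$ with the following properties.

* The set $U$ is the complement of an effective ample Cartier divisor $A$.
* There are $z_1,\dots,z_r\in\mathcal O(U)$ whose differentials form a basis of $T^*_{\mathcal F}$ on $U$.

Let $\partial_1,\dots,\partial_r$ be the dual basis of $T_{\mathcal F}$. These vector fields commute, because their brackets lie in $T_{\mathcal F}$ and kill $z_1,\dots,z_r$. Let $K$ be the divisor of the rational section $dz_1\wedge\dots\wedge dz_r$ of $\mathcal O_X(K_{\mathcal F})$. Its support does not meet $U$.

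Complete $z_1,\dots,z_r$ to a system of generators $z_1,\dots,z_n$ of $\mathcal O(U)$. There are polynomials $g_{ij}$ such that
$$\partial_iz_j=g_{ij}(z_1,\dots,z_n).\tag{1}$$
After adding the coefficients of the $g_{ij}$ to the list of the $z_j$, as constant functions, we may assume that the $g_{ij}$ have integer coefficients. After replacing $A$ by a multiple, we have $\operatorname{div}z_j+A\ge0$ for all $j$.

Let $V_k\subset\mathcal O(U)$ be the span of the monomials of degree at most $k$ in the $z_j$. For $p\in U$, let $(\mathcal O,\mathfrak m)$ be the analytic local ring at $p$ of the local leaf.

On a leaf, (1) says that the $z_j$ form a Noetherian chain in the variables $z_1,\dots,z_r$. Hence [12, Theorem 1], restated in [2], gives the following bound.

**Multiplicity estimate ([12]).** *There is an integer $c_1\ge1$, independent of $p$, such that for all $k\geq1$ and all $\psi_1,\dots,\psi_r\in V_k$ having an isolated common zero at $p$ on the leaf,*
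$$\dim_{\mathbb C}\mathcal O/(\psi_1,\dots,\psi_r)\le\mu(k):=c_1k^{c_1}.$$

### 1.B *Interpolation at a transcendental point*

**Lemma 1.** *There is an integer $c_0\ge 1$ with the following property. Let $\lambda\ge2$ be an integer and put $e:=\lambda^{c_0}$. Then at every transcendental point $p\in U$ the map*
$$V_{(r+1)e}\longrightarrow\mathcal O/\mathfrak m^{\lambda e}$$
*is surjective.*

*Proof.* Let $Z$ be an irreducible analytic germ at $p$, contained in the leaf, of dimension $d\ge1$. Its Zariski closure has dimension at least $d+1$. Otherwise $Z$ would be a branch of an algebraic variety, and cutting by $d-1$ general hyperplanes through $p$ would give a branch of an algebraic curve inside the leaf. Thus $d+1$ of the $z_j$ are algebraically independent on $Z$, and
$$\dim (V_k|_Z)\ \ge\ \frac{k^{d+1}}{(d+1)!}.\tag{2}$$

Put $k_0:=1$ and $k_i:=(r+1)!\,\mu(k_{i-1})\lambda^r+1$. We construct $f_i\in V_{k_i}$, for $1\le i\le r$, such that the rings $R_0:=\mathcal O$ and $R_i:=\mathcal O/(f_1,\dots,f_i)$ satisfy
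$$\dim R_i=r-i,\qquad f_i\in\mathfrak m^{\lambda k_i}R_{i-1}.\tag{3}$$

Assume that $f_1,\dots,f_{i-1}$ are given, and let $d:=r-i+1$. Choose $d$ linear forms in $z_1-z_1(p),\dots,z_r-z_r(p)$ that form a system of parameters of $R_{i-1}$, and let $\mathfrak q$ be the ideal they generate. By the multiplicity estimate, $R_{i-1}/\mathfrak q$ has length at most $\mu(k_{i-1})$. There are at most $j^d$ monomials of degree less than $j$ in $d$ variables, so
$$\dim_{\mathbb C}R_{i-1}/\mathfrak m^j\le\dim_{\mathbb C}R_{i-1}/\mathfrak q^j\le\mu(k_{i-1})\,j^d .$$
The kernel of $V_{k_i}\to R_{i-1}/\mathfrak m^{\lambda k_i}$ therefore has codimension at most
$$\mu(k_{i-1})(\lambda k_i)^d<\frac{k_i^{d+1}}{(d+1)!}.$$
The germ defined by $f_1,\dots,f_{i-1}$ has finitely many components, all of dimension $d$. By (2), a general element $f_i$ of this kernel vanishes identically on none of them. This proves (3).

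The number $\mu(k_r)$ is a polynomial in $\lambda$ that does not depend on $p$. Choose $c_0$ such that $\mu(k_r)\le\lambda^{c_0}=e$ for all $\lambda\ge2$. Then $R_r$ has length at most $e$, so $\mathfrak m^eR_r=0$ and $V_e$ surjects onto $R_r$.

Suppose now that $V_b$ surjects onto $R_i/\mathfrak m^{\lambda e}$. By repeated division by $f_i$, every element of $R_{i-1}/\mathfrak m^{\lambda e}$ can be written as $\sum_jf_i^jv_j$ with $v_j\in V_b$. By (3), the terms with $jk_i\ge e$ vanish. Hence $V_{b+e}$ surjects onto $R_{i-1}/\mathfrak m^{\lambda e}$. Descending from $i=r$ to $i=1$ proves the lemma. ∎

### 1.C *The Wronskians*

**Lemma 2.** *There is a constant $c$ with the following property. For every integer $\lambda\ge2$ and every transcendental point $p\in U$, there are integers $a,b>0$ and a polynomial $P\in\mathbb Z[Z_1,\dots,Z_n]$ such that $W:=P(z_1,\dots,z_n)$ satisfies $W(p)\neq0$ and*
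$$\operatorname{div}W+aK+bA\ge0,\qquad \frac ba\le\frac c\lambda,\qquad s(P)\le c\,a\log\lambda .\tag{4}$$

*Proof.* With $e$ as in Lemma 1, put $m:=\lambda e-1$ and $k:=(r+1)e$. Let $\ell:=\binom{m+r}{r}$ be the number of $\alpha\in\mathbb N^r$ with $|\alpha|\le m$. By Lemma 1, there are monomials $v_1,\dots,v_\ell$ of degree at most $k$ in the $z_j$ whose images form a basis of $\mathcal O/\mathfrak m^{m+1}$. Define
$$W:=\det\big(\partial^\alpha v_j\big)_{|\alpha|\le m,\ 1\le j\le\ell},\qquad a:=\frac1r\sum_{|\alpha|\le m}|\alpha|=\frac{\ell m}{r+1},\qquad b:=\ell k .$$
The number $a=\sum_\alpha\alpha_1$ is an integer. We have $W(p)\ne0$ and $b/a\le2(r+1)^2/\lambda$.

Let $\xi$ be the generic point of a prime divisor of $X$. It lies in $X^\circ$, because $X\setminus X^\circ$ has codimension at least two. Choose functions $y_1,\dots,y_r$, regular at $\xi$, whose differentials form a basis of $T^*_{\mathcal F}$ there, and let $\partial'_1,\dots,\partial'_r$ be the dual basis. Let $g$ be a local equation of $A$. The functions $g^kv_j$ are regular at $\xi$, and hence so is
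$$W':=\det\big(\partial'^{\,\alpha}(g^kv_j)\big).$$

Put $J:=(\partial'_iz_j)_{1\le i,j\le r}$. The order of $\det J$ at $\xi$ is the coefficient of $K$ there. Multiplication by $g^k$ acts on jets by a triangular matrix with diagonal entries $g^k$. The passage from $(\partial^\alpha)$ to $(\partial'^{\,\alpha})$ is block triangular, with diagonal blocks $\operatorname{Sym}^iJ$ for $0\le i\le m$. Therefore
$$W'=g^{b}(\det J)^{a}\,W,$$
which gives the first inequality in (4).

Let $\delta\geq 1$ bound the degrees of the $g_{ij}$, and let $G\ge1$ bound the norms $\|g_{ij}\|_1$. Computed by means of (1), the function $\partial^\alpha v_j$ is an integer polynomial in the $z_j$ of degree at most $k+m\delta$ and of norm at most $(G(k+m\delta))^m$. Thus $W=P(z)$ with
$$\deg P\le\ell(k+m\delta),\qquad\|P\|_1\le\ell!\,\big(G(k+m\delta)\big)^{m\ell}.$$
Since $k\le(r+1)m$, $\ell\le(m+1)^r$ and $m<\lambda^{c_0+1}$, we obtain $s(P)=O(\ell m\log\lambda)=O(a\log\lambda)$. ∎

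### 1.D *A criterion for torsion*

**Lemma 3.** *Let $C$ be a smooth connected complex projective curve, and let $z_1,\dots,z_n$ be rational functions on $C$. Let $D$ be a $\mathbb Q$-divisor of degree zero and $B$ an effective $\mathbb Q$-divisor. Suppose that there are polynomials $P_\lambda\in\mathbb Z[Z_1,\dots,Z_n]$ and integers $a_\lambda,b_\lambda>0$ such that $w_\lambda:=P_\lambda(z)\ne0$,*
$$\operatorname{div}w_\lambda+a_\lambda D+b_\lambda B\ge0,$$
*and, as $\lambda\to\infty$,*
$$\frac{b_\lambda}{a_\lambda}\to0,\qquad\frac{b_\lambda\,s(P_\lambda)}{a_\lambda^2}\to0 .\tag{5}$$
*Then $D\sim_{\mathbb Q}0$.*

*Proof.* After raising the $P_\lambda$ to a fixed power, we may assume that $D$ and $B$ are integral. Suppose that $D$ is not torsion. We omit the index $\lambda$, and $c$ denotes various constants independent of $\lambda$. We write $h$ for the absolute logarithmic Weil height. The height of a polynomial is the projective height of its vector of coefficients.

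*We first specialize to $\overline{\mathbb Q}$.* Fix a point $o\in C$ and a non-constant rational function $t$ on $C$. The curve, the functions $t$ and $z_j$, the point $o$ and the points of $D$ and $B$ are defined over a subfield $F\subset\mathbb C$ that is finitely generated over $\overline{\mathbb Q}$. They extend to a smooth projective family $\mathcal C\to S$, where $S$ is a smooth $\overline{\mathbb Q}$-variety with function field $F$. We may assume that $t$ defines a finite morphism $\mathcal C\to\mathbb P^1_S$.

A non-torsion section of an abelian scheme over a $\overline{\mathbb Q}$-variety takes a non-torsion value at some algebraic point [17]. So we can fix $s\in S(\overline{\mathbb Q})$ such that $D_s$ is not torsion.

Let $u=(u_1,\dots,u_f)$ be local parameters of $S$ at $s$. The lexicographically least exponent in the Taylor expansion defines a valuation $v$ of $F$, centred at $s$, with residue field $\overline{\mathbb Q}$. Extend $v$ to $\overline F$. This gives a specialization map $x\mapsto\bar x$ from $C(\overline F)$ to $\mathcal C_s(\overline{\mathbb Q})$, compatible with $t$ and with linear equivalence. Write
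$$\operatorname{div}w+aD+bB=x_1+\dots+x_M,\qquad M=b\deg B,\quad x_i\in C(\overline F).$$

*We claim that*
$$\sum_{i=1}^Mh\big(t(\bar x_i)\big)\le c\,\big(s(P)+M\big).\tag{6}$$
The field $F(C)$ is a finite extension of $\overline{\mathbb Q}(u,t)$. In a fixed basis, multiplication by $z_j$ has matrix $T_j/q$, where $q$ and the entries of $T_j$ lie in $\overline{\mathbb Q}[u,t]$. The norm of $q^{\deg P}w$ is the non-zero polynomial
$$R(u,t)=\det\big(q^{\deg P}P(T_1/q,\dots,T_n/q)\big).$$
The $\ell^1$ norms at the archimedean places and the Gauss norms at the finite places are submultiplicative. Since $q$ and the $T_j$ are fixed, this gives
$$\deg R+h(R)\le c\,s(P).$$

Let $\Sigma\subset C(\overline F)$ be the finite set formed by the points of $D$ and $B$, the poles of $t$, and the zeros of $q(u,t)$. It does not depend on $\lambda$, so the $x_i$ lying in $\Sigma$ contribute at most $cM$ to (6).

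Let $\tau\in\overline F$ satisfy $q(u,\tau)\ne0$. The characteristic polynomials of the $z_j$ have coefficients regular at $t=\tau$. Hence $w$ and all its conjugates have no pole above $\tau$, and
$$\operatorname{ord}_{t=\tau}R\ \ge\sum_{t(x)=\tau}\operatorname{ord}_xw .$$
Thus the values $t(x_i)$ with $x_i\notin\Sigma$ are among the roots of $R\in\overline F[t]$, counted with multiplicity.

Let $R_0\in\overline{\mathbb Q}[t]$ be the coefficient in $R$ of the lexicographically least monomial in $u$ that occurs. By Gauss's lemma for $v$, the roots of $R$ that do not specialize to $\infty$ specialize exactly to the roots of $R_0$, with multiplicities. The coefficients of $R_0$ are among those of $R$, so $h(R_0)\le h(R)$. The sum of the heights of the roots of $R_0$ is at most $h(R_0)+\deg R_0\cdot\log2$, by [4, Theorem 1.6.13]. Since $h(\infty)=0$, this proves (6).

*Finally we pass to the Jacobian of $\mathcal C_s$.* Let $|\cdot|$ be the square root of the Néron–Tate height attached to a symmetric ample divisor. It is a seminorm, which vanishes exactly on the torsion points [4, Chapter 9]. As $t^*\mathcal O(1)$ is ample, every $x\in\mathcal C_s(\overline{\mathbb Q})$ satisfies
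$$|x-\bar o|^2\le c\,\big(h(t(x))+1\big).$$
We have the linear equivalence
$$aD_s+b\big(B_s-(\deg B)\,\bar o\big)\ \sim\ \sum_{i=1}^M(\bar x_i-\bar o).$$
The Cauchy–Schwarz inequality and (6) now give
$$a\,|D_s|\le cb+\Big(M\sum_i|\bar x_i-\bar o|^2\Big)^{1/2}\le cb+c\,\big(b\,s(P)+b^2\big)^{1/2}.$$
Divide by $a$ and let $\lambda\to\infty$. By (5) we get $|D_s|=0$, which contradicts the choice of $s$. ∎

### 1.E *End of the proof*

Let $y\in Y$ be such that $p:=\varphi(y)$ is transcendental, and choose $U\ni p$ as in 1.A. For each $\lambda$, let $W_\lambda=P_\lambda(z)$ be given by Lemma 2. The pull-backs
$$D:=\varphi^*K,\qquad B:=\varphi^*A,\qquad w_\lambda:=W_\lambda\circ\varphi$$
are well defined, and $w_\lambda(y)\ne0$. From (4) we obtain
$$G_\lambda:=\operatorname{div}w_\lambda+a_\lambda D+b_\lambda B\ge0,\qquad\frac{b_\lambda}{a_\lambda}\le\frac c\lambda,\qquad\frac{b_\lambda\,s(P_\lambda)}{a_\lambda^2}\le c^2\,\frac{\log\lambda}{\lambda}.\tag{7}$$
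The first two inequalities show that $D$ is pseudo-effective, whatever the dimension of $Y$. If $Y$ is a curve and $\kappa_\sigma(D)=0$, then $\deg D=0$, and Lemma 3 gives $D\sim_{\mathbb Q}0$. ∎

**Remark 1.** The foliation itself is never specialized, since algebraic curves could appear in its leaves. We specialize only the divisors $G_\lambda$. This is possible even when $w_\lambda$ vanishes identically on $\mathcal C_s$.

## §2. Proof of Theorem 1 in the general case

We keep the notation of 1.E, and assume that $\kappa_\sigma(D)=0$. We use the following properties of the asymptotic multiplicities $\sigma_\Gamma$ along prime divisors $\Gamma$, and of the divisor $N:=\sum_\Gamma\sigma_\Gamma(D)\Gamma$. They are proved in [19, III.1 and V.1].

* The function $\sigma_\Gamma$ is homogeneous, subadditive and lower semicontinuous on the pseudo-effective cone. If $G\ge0$, then $0\leq\sigma_\Gamma(G)\le\operatorname{mult}_\Gamma G$.
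* If $E\ge0$ is supported on $N$, then $\sigma_\Gamma(E)=\operatorname{mult}_\Gamma E$ for every $\Gamma$.
* The components of $N$ are numerically independent, and $\kappa_\sigma(D)=0$ implies $D\equiv N$. In particular, $N$ is a $\mathbb Q$-divisor.

To apply Lemma 3 to $D-N$, we need to know that $G_\lambda$ contains $a_\lambda N$ up to an error of order $b_\lambda$.

**Lemma 4.** *There is an integer $c_2\geq 0$ such that $G_\lambda\ge a_\lambda N-c_2b_\lambda N_{\rm red}$ for all $\lambda$.*

*Proof.* Write $G_\lambda=G'_\lambda+G''_\lambda$, where $G''_\lambda$ is supported on $N$ and $G'_\lambda\ge0$ has no component in common with $N$. Put
$$E_\lambda:=\frac{a_\lambda N-G''_\lambda}{b_\lambda},\qquad\text{so that}\qquad \frac{G'_\lambda}{b_\lambda}\equiv B+E_\lambda .$$
It suffices to show that the $E_\lambda$ are bounded in the finite-dimensional space of $\mathbb R$-divisors supported on $N$.

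If they are not, then along a subsequence $\|E_\lambda\|\to\infty$ and $E_\lambda/\|E_\lambda\|$ tends to some $E\ne0$. The class of $E$ is a limit of classes of positive multiples of the $G'_\lambda$. Hence $E$ is pseudo-effective, and $\sigma_\Gamma(E)=0$ for every component $\Gamma$ of $N$.

Write $E=E^+-E^-$, with $E^\pm$ effective and without common component. For a component $\Gamma$ of $E^+$ we would have
$$\operatorname{mult}_\Gamma E^+=\sigma_\Gamma(E^+)\le\sigma_\Gamma(E)+\sigma_\Gamma(E^-)=0 .$$
So $E^+=0$. Then $-E^-$ is pseudo-effective, which forces $E=0$, a contradiction. ∎

By Lemma 4,
$$\operatorname{div}w_\lambda+a_\lambda(D-N)+b_\lambda(B+c_2N_{\rm red})\ge0.\tag{8}$$
Choose a smooth curve $C\subset Y$ through $y$, not contained in $N$, which is a complete intersection of very ample divisors. Since $\varphi(y)\in U$ and $w_\lambda(y)\ne0$ for every $\lambda$, we can restrict (8) to $C$. By (7) and Lemma 3, the restriction $(D-N)|_C$ is torsion.

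A multiple of $D-N$ lies in $\operatorname{Pic}^0(Y)$, and the map $\operatorname{Pic}^0(Y)\to\operatorname{Pic}^0(C)$ has finite kernel by the Lefschetz theorem. Hence $D\sim_{\mathbb Q}N$. It follows that $0\le\kappa(D)\le\kappa_\sigma(D)=0$, and Theorem 1 is proved. ∎

**Remark 2.** Once the $W_\lambda$ are constructed, we only use that $\varphi(y)\in U$ and that $W_\lambda(\varphi(y))\ne0$ for all $\lambda$. These conditions hold at a very general point of $Y$. So the conclusions of Theorem 1 also hold on every submanifold of $Y$ through a very general point.

## §3. Some consequences

We first give the degree zero counterpart of the Bogomolov–McQuillan theorem for foliations by curves.

**Corollary 1.** *Assume that $r=1$. Let $C$ be a smooth connected projective curve and $\varphi:C\to X^\circ$ a morphism. If $\varphi^*T_{\mathcal F}$ has degree zero and is not torsion, then the closure of every leaf meeting $\varphi(C)$ is a rational curve.*

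*Proof.* Let $\sigma\subset C\times X$ be the graph of $\varphi$. The local leaves through the points $\varphi(y)$ form a smooth germ of surface $\Lambda\subset C\times X$ along $\sigma$. The normal bundle of $\sigma$ in $\Lambda$ is $\varphi^*T_{\mathcal F}$.

By Theorem 1, each fibre $\Lambda_y$ is a branch of an algebraic curve. Fix a projective embedding of $X$. Since $C$ is uncountable, for some $d$ these curves have degree at most $d$ for infinitely many $y$. At such $y$, the map from forms of degree $k$ to their $m$-jets along $\Lambda_y$ has rank at most $dk+1$, for all $k$ and $m$. The same bound then holds at the generic point of $C$, so the Zariski closure of $\Lambda$ is a surface.

The germ $\Lambda$ lifts to the normalization of this surface, which is smooth along the lift of $\sigma$. Resolving the singularities, we obtain a smooth projective surface $S$ and a fibration $S\to C$ with connected fibres. It has a section $\sigma$ whose normal bundle has degree zero and is not torsion.

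Suppose that the fibres have genus $g\ge1$. Let $S'\to C$ be the relatively minimal model, and let $\sigma'$ be the image of $\sigma$. We use the following classical facts [1], [21].

* The divisor $K_{S'/C}$ is nef.
* If $g=1$, then $12K_{S'/C}$ is linearly equivalent to the pull-back of an effective divisor on $C$.
* If $g\ge2$ and $K_{S'/C}^2=0$, the fibration is locally trivial.

We have $0=\sigma^2\le\sigma'^2=-K_{S'/C}\cdot\sigma'\le0$. So $S\to S'$ is an isomorphism near $\sigma$, and $K_{S'/C}\cdot\sigma'=0$.

If $g=1$, the second fact shows that the normal bundle of $\sigma'$ is torsion. If $g\ge2$, the Hodge index theorem gives $K_{S'/C}^2=0$. After a finite étale base change the fibration is then a product, and a section of square zero is constant. Again the normal bundle is torsion.

Both cases are impossible, so $g=0$. Every component of every fibre of $S\to C$ is therefore rational. ∎

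**Remark 3.** A line subbundle $L$ of the Lie algebra of an abelian scheme over $C$ defines a regular foliation without rational leaves. Corollary 1, applied to the zero section, shows that $L$ is torsion if $\deg L=0$. This special case is known, and follows from Deligne's finiteness theorem [8, 4.2.8].

Next, Theorem 1 shows that abundance of $\varphi^*K_{\mathcal F}$ can be read off from its numerical class.

**Corollary 2.** *In the situation of Theorem 1, assume that $\varphi^*K_{\mathcal F}$ is numerically equivalent to a nef and abundant $\mathbb Q$-divisor $G$. Then $\varphi^*K_{\mathcal F}$ is nef and abundant.*

*Proof.* By [15, Proposition 2.1], after a modification of $Y$ there is a fibration $g:Y\to Z$ onto a projective manifold such that $G\sim_{\mathbb Q}g^*H$, with $H$ nef and big. By Remark 2, the numerically trivial class $\rho:=\varphi^*K_{\mathcal F}-G$ is torsion on a very general fibre $Y_z$.

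A holomorphic one-form on $Y$ that vanishes on $Y_z$ comes from $Z$. Hence the identity component of the kernel of $\operatorname{Pic}^0(Y)\to\operatorname{Pic}^0(Y_z)$ is $g^*\operatorname{Pic}^0(Z)$. So $\rho\sim_{\mathbb Q}g^*\rho_Z$ with $\rho_Z\equiv0$, and $\varphi^*K_{\mathcal F}$ is $\mathbb Q$-linearly equivalent to the pull-back of the nef and big class $H+\rho_Z$. ∎

Finally, the constants of Lemma 2 do not depend on the point. This gives an arithmetic counterpart of the pseudo-effectivity of $K_{\mathcal F}$.

**Theorem 2.** *Assume that $X$ and $\mathcal F$ are defined over $\overline{\mathbb Q}$. Let $h_{K_{\mathcal F}}$ be a Weil height for $K_{\mathcal F}$, and let $h\ge2$ be a Weil height for an ample divisor. There is a constant $c$ such that every transcendental point $p\in X^\circ(\overline{\mathbb Q})$ satisfies*
$$h_{K_{\mathcal F}}(p)\ \ge\ -c\,\log h(p).$$

*Proof.* Finitely many sets $U$ as in 1.A, defined over $\overline{\mathbb Q}$, cover $X^\circ$, so we may fix one of them. After replacing $W$, $K$ and $A$ by $W^j$, $jK$ and $jA$ for a fixed $j$, we may assume that $K$ is Cartier. The letter $c$ denotes constants independent of $\lambda$ and $p$.

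Take a resolution of $X$ that is an isomorphism over $U$. Choose a normal, flat, projective model $\mathcal X$ of it over the ring of integers of a number field over which the $z_j$ are defined. We may assume that the pull-backs of $K$ and $A$ extend to Cartier divisors $\mathcal K$ and $\mathcal A$. Give $\mathcal O(\mathcal K)$ and $\mathcal O(\mathcal A)$ smooth hermitian metrics, and let $h_K$ and $h_A$ be the associated heights.

There is an integer $M\ge1$ such that, along every vertical prime divisor, the orders of the $z_j$ and the coefficients of $\mathcal K$ and $\mathcal A$ are at least $-\operatorname{ord}M$. With the notation of Lemma 2, it follows that
$$\theta:=M^{\deg P+a+b}\,W$$
is a regular section of $\mathcal O_{\mathcal X}(a\mathcal K+b\mathcal A)$.

On each component of $\mathcal X(\mathbb C)$, fix a Kähler form $\omega$ and a closed ball lying over $U$. By (4), we have $\log\|\theta\|\le ca\log\lambda$ on these balls. Moreover $\log\|\theta\|$ is $ca\,\omega$-plurisubharmonic. The $\omega$-plurisubharmonic functions with maximum $0$ form a bounded subset of $L^1$ [13], so their maxima on a fixed ball are bounded below. Consequently $\log\|\theta\|\le ca\log\lambda$ on all of $\mathcal X(\mathbb C)$.

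Since $\theta(p)\ne0$, we may compute the height of $p$ with this section (see [14, B.10]). We get
$$a\,h_K(p)+b\,h_A(p)\ge-ca\log\lambda .$$
Using $b/a\le c/\lambda$ and $h_A\le c\,h$, we obtain
$$h_K(p)\ge-c\,\frac{h(p)}{\lambda}-c\log\lambda\qquad\text{for every integer }\lambda\ge2 .$$
It remains to take $\lambda=\lceil h(p)\rceil$. ∎
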